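\documentclass[a4paper,oneside]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[DIV=11]{typearea}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\iu}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ce}{\coloneqq}

\begin{document}

\title[Stochastic flows for hyperbolic SPDEs]{Stochastic flows for hyperbolic SPDEs with nonlinear multiplicative noise}
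\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask whether a semilinear SPDE whose leading operator generates a unitary group can be solved for all initial values outside a single null set. We consider Schrödinger equations and other hyperbolic systems on a closed manifold of dimension $d$. The coefficients are arbitrary smooth Nemytskii operators, and the noise is white in time and may be infinite-dimensional. We prove that such an equation generates a local flow of diffeomorphisms, with the perfect cocycle property, on
\[
 H^{\gamma-}=\bigcap_{\rho<\gamma}H^\rho\qquad\text{for every }\gamma\in(d,\infty].
\]
The arbitrarily small loss of derivatives is necessary, since a linear Schrödinger equation driven by one Brownian motion has no local flow on any $H^\gamma$. The proof combines a two-space stability argument with a logarithmic maximal estimate for matrix-valued linear SDEs and chaining over the initial values.
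\end{abstract}

\maketitle

\section{Introduction}

This article concerns the dependence on the initial value for stochastic evolution equations
\begin{equation}\label{eq:intro}
 \rmd U+AU\,\rmd t=F(U)\,\rmd t+\sum_{k\ge1}G_k(U)\,\rmd W^k,\qquad U_0=\xi .
\end{equation}
The operator $-A$ generates a unitary group, $F$ and $G_k$ are nonlinear superposition operators, and the $W^k$ are independent Brownian motions. We use the word \emph{hyperbolic} in the broad sense of \cite{KK}, so that Schrödinger, Dirac and Maxwell's equations are included.

It\^o's theory solves \eqref{eq:intro} outside a null set which depends on $\xi$. Our goal is to remove this dependence and to obtain, for almost every realisation of the noise, a dynamical system on a space of initial values. This is a prerequisite for the theory of random dynamical systems \cite{Arnold}, and it also gives a meaning to \eqref{eq:intro} for initial values that anticipate the noise.

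\subsection*{Stochastic flows for SPDEs}

Every finite-dimensional SDE with smooth coefficients generates a local flow of diffeomorphisms \cite[Sec.~4.7]{Kunita}. The proof relies on Kolmogorov's continuity criterion. In infinite dimensions this criterion is unavailable and the statement is false, as shown by Skorokhod's diagonal equation \cite{Skorokhod} and by Mohammed's delay equation \cite{Mohammed}. Which SPDEs generate flows is a long-standing question, particularly for nonlinear multiplicative noise; see \cite{Flandoli,MZZ,HN}.

The known positive answers use additional structure. Additive noise, and suitable linear noise, can be removed by a change of variables; see \cite{Flandoli,MZZ} and, for Schrödinger equations on $\R^d$, \cite{BRZ}. Scalar first order equations can be solved along characteristics \cite[Ch.~6]{Kunita}. Nonlinear noise has been treated by rough path methods \cite{GT,GH,HN}, where an analytic semigroup restores the spatial regularity that is spent on time regularity. Closest to our setting are the recent pathwise theories for stochastic wave equations \cite{CLO} and for equations with modulated dispersion \cite{CGLLO}. In the first case the Duhamel integral gains a derivative, and in the second the modulation regularises. A related paper on Schrödinger equations is listed as in preparation in \cite{SLO}, and we have not seen it.

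None of these mechanisms is available for \eqref{eq:intro} in general. To our knowledge, the existence of a flow has been open even for smooth solutions of the Schrödinger equation on the circle with a general nonlinear noise coefficient and one Brownian motion.

\subsection*{Main result}

Let $(\Omega,\mathcal F,\PP)$ be the canonical space of a sequence of independent two-sided Brownian motions, with the shifts $\theta_t\omega=\omega(t+\cdot)-\omega(t)$. A \emph{local flow} on a metrisable space $\cX$ consists of a shift-invariant set $\Omega^*$ of full measure, open intervals $I(\omega,\xi)\ni0$, and a measurable map $\varphi(t,\omega,\xi)\in\cX$, defined for $t\in I(\omega,\xi)$. For \emph{every} $\omega\in\Omega^*$ we require:
\begin{enumerate}[(F1)]
\item the set $\{(t,\xi):t\in I(\omega,\xi)\}$ is open, $\varphi(\cdot,\omega,\cdot)$ is continuous on it, and $\varphi(0,\omega,\xi)=\xi$;
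\item if $s\in I(\omega,\xi)$ and $\eta=\varphi(s,\omega,\xi)$, then $I(\theta_s\omega,\eta)=I(\omega,\xi)-s$, and $\varphi(t+s,\omega,\xi)=\varphi(t,\theta_s\omega,\eta)$ on this interval.
\end{enumerate}
This is a local random dynamical system in the sense of \cite{Arnold}. It is \emph{generated by} \eqref{eq:intro} if, for each $\xi\in\cX$, the restriction of $\varphi(\cdot,\cdot,\xi)$ to $I(\cdot,\xi)\cap[0,\infty)$ is almost surely the maximal mild solution.

Let $\cM$ be a closed Riemannian manifold of dimension $d$ and write $H^\rho=H^\rho(\cM;\R^m)$. The intersection $H^{\gamma-}=\bigcap_{\rho<\gamma}H^\rho$ is a Fréchet space, and $H^{\infty-}=C^\infty$. A map between open subsets of Fréchet spaces is called smooth if all its iterated directional derivatives exist and are jointly continuous.

\begin{theorem}\label{thm:intro}
Suppose that
\begin{itemize}
\item $-A$ generates a $C_0$-group of isometries on $L^2(\cM;\R^m)$ which leaves the eigenspaces of the Laplacian invariant,
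\item $F(u)=g_0(\cdot,u(\cdot))$ and $G_k(u)=g_k(\cdot,u(\cdot))$ with $g_k\in C^\infty(\cM\times\R^m;\R^m)$,
\item $\sum_{k\ge0}\|g_k\|_{C^j(\cM\times\{|z|\le R\})}^2<\infty$ for all $j,R\in\N$.
\end{itemize}
Then, for every $\gamma\in(d,\infty]$, equation \eqref{eq:intro} generates a local flow on $H^{\gamma-}$. The maps $\varphi(t,\omega,\cdot)$ are smooth diffeomorphisms between open subsets of $H^{\gamma-}$.
\end{theorem}

Theorem~\ref{thm:intro} follows from the abstract Theorem~\ref{thm:main}, which also contains a blow-up criterion and the convergence of the spectral Galerkin method, locally uniformly in the initial value. For each fixed $\xi\in H^\gamma$ the It\^o solution stays in $H^\gamma$. Nevertheless, $H^{\gamma-}$ cannot be replaced by $H^\gamma$.

\begin{theorem}\label{thm:negative}
The equation $\rmd U=\iu\,\partial_x^2U\,\rmd t+e^{2\iu x}U\,\rmd W^1$ on $\R/2\pi\mathbb Z$ does not generate a local flow on $H^\gamma$ for any $\gamma\in\R$.
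\end{theorem}

The mechanism behind Theorem~\ref{thm:negative} is that of Skorokhod's example, and statements of this kind may well be known. We include it because it shows that no pathwise argument which closes in one Sobolev space can cover the class of Theorem~\ref{thm:intro}. The contributions of this paper are:
\begin{itemize}
\item flows for \emph{general nonlinear multiplicative noise without any smoothing}, with no commutativity condition and no restriction on the order of $A$;
\item a \emph{perfect cocycle} for infinite-dimensional noise that is white in time;
\item an \emph{arbitrarily small loss of derivatives}, independent of the length of the time interval.
\end{itemize}

The result has three limitations. First, the flow is local. This is unavoidable in the present generality, even for bounded $g_k$, because the example of \cite{LS} can be embedded through spatially constant solutions. If all It\^o solutions are global, then a generic orbit is global (Corollary~\ref{cor:generic}), but we do not decide whether every orbit is. Second, the It\^o theory only needs $\gamma>d/2$, and the range $d/2<\gamma\le d$ remains open. Third, we use the compactness of $\cM$.

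\subsection*{Method of proof}

We take our starting point from the analysis of Milstein schemes by Kastner and Klioba \cite{KK}, which builds on \cite{Kato,KV}. There, differences of solutions are estimated only in a weak norm, while a stronger norm is controlled by linear growth alone. Moreover, when many stochastic integrals have to be bounded at once, a logarithmic square function estimate \cite{KV,CvW} does so at the cost of the square root of the logarithm of their number. In \cite{KK} these integrals are indexed by time steps. We apply the same idea to Fourier modes and to initial values.

Truncate the equation at frequency $N$. For one initial value, the linearised equation is a linear SDE in dimension $O(N^d)$. A matrix version of the logarithmic estimate bounds the operator norm of its solution by $\exp(C\sqrt{\log N})$. The logarithm now stands in the exponent, but the bound is still smaller than every power of $N$.

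Its tails are log-normal, however, and these are too heavy for a union bound over a Sobolev ball. We therefore chain \emph{multiplicatively}. If $Z(\xi)$ and $Z(\eta)$ are the propagators for two nearby initial values, then $Z(\eta)^{-1}Z(\xi)$ solves a linear SDE with small coefficients, as long as the flow is Lipschitz. We stop the whole flow when its Lipschitz constant reaches a threshold. On time intervals of length $L/\log N$, chaining then gives the bound $e^{c\sqrt L}$, with $c$ \emph{independent of the threshold}. Hence the threshold is not reached. Multiplying over $O(L^{-1}\log N)$ intervals and taking $L$ large gives a stability constant $N^\eps$ for all initial values at once. The consistency error is a negative power of $N$, so the Galerkin flows converge.

Bounding random matrix products through Schatten norms is a known technique, see \cite{HNTW}. Chaining is due to Kolmogorov and Dudley \cite{Dudley}, and its use for finite-dimensional flows is surveyed in \cite{Scheutzow}. To pass from linear growth to a linear equation in the strong norm we use Meyer's linearisation \cite{Meyer}.

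\subsection*{Overview}
Section~\ref{sec:prelim} contains the probabilistic estimates, and Section~\ref{sec:setting} the abstract setting. Pathwise stability of the Galerkin flows is proved in Section~\ref{sec:stability}. The flow is constructed in Section~\ref{sec:flow}. In Section~\ref{sec:applications} we prove Theorems~\ref{thm:intro} and~\ref{thm:negative} and discuss examples.

\section{Preliminaries}\label{sec:prelim}

\subsection*{Notation}
We put $W^0_t\ce t$ and $G_0\ce F$. The filtration at time $t$ is generated by the increments of the noise before $t$ and is completed. A Euclidean space is a finite-dimensional real Hilbert space. For an invertible operator $Z$ on such a space, let
\[
 \ell(Z)\ce\log\max\{\|Z\|,\|Z^{-1}\|\},
\]
where $\|\cdot\|$ is the operator norm. Then $\ell(ZZ')\le\ell(Z)+\ell(Z')$, and $\ell$ is invariant under multiplication by orthogonal maps. A $\delta$-net of a metric space is a subset that has distance at most $\delta$ from each point.

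\subsection{Flows in finite dimensions}
The following is the combination of \cite[Thm.~4.6.5]{Kunita} with the perfection theorem of \cite{AS}; see also \cite[Sec.~2.3]{Arnold}.

\begin{theorem}\label{thm:kunita}
Let $E$ be a Euclidean space, $\cA\in\cL(E)$, and let $V_k$ be smooth vector fields on $E$ with $\sum_{k\ge0}\|V_k\|_{C_b^j}^2<\infty$ for all $j$. Then there are smooth diffeomorphisms $\Phi_{s,t}(\omega)$ of $E$, measurable in $\omega$, such that for all $\omega\in\Omega$ and $s,t,t',h\in\R$
\[
 \Phi_{t,t'}(\omega)\circ\Phi_{s,t}(\omega)=\Phi_{s,t'}(\omega),\qquad \Phi_{s,t}(\theta_h\omega)=\Phi_{s+h,t+h}(\omega).
\]
Both $\Phi_{s,t}\xi$ and $D\Phi_{s,t}(\xi)$ are continuous in $(s,t,\xi)$. For fixed $s$ and $\xi$, the process $u_t=\Phi_{s,t}\xi$, $t\ge s$, solves $\rmd u+\cA u\,\rmd t=\sum_{k\ge0}V_k(u)\,\rmd W^k$ with $u_s=\xi$.
\end{theorem}

\subsection{A logarithmic maximal estimate}
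The next lemma is a multiplicative analogue, in operator norm, of \cite[Prop.~2.3]{KV}.

\begin{lemma}\label{lem:log}
Let $E$ be a Euclidean space and $\beta_0,\beta>0$. Let $C_k$ be progressively measurable $\cL(E)$-valued processes with $\|C_0\|\le\beta_0$ and $\sum_{k\ge1}\|C_k\|^2\le\beta^2$. The solution of $\rmd Z=\sum_{k\ge0}C_kZ\,\rmd W^k$, $Z_0=\mathrm I$, is invertible, and for all $\tau,q>0$
\[
 \PP\Big(\sup_{t\le\tau}\ell(Z_t)>(\beta_0+2\beta^2)\tau+2\beta\sqrt{q\tau}\Big)\le2e^{-q}\dim E .
\]
\end{lemma}

\begin{proof}
For $p\in\N$ let $f(Z)\ce\operatorname{tr}(Z^\top Z)^p$, the $2p$-th power of the Schatten norm of order $2p$. Differentiating this product of $2p$ factors and using Hölder's inequality for Schatten norms gives
\[
 |Df(Z)[CZ]|\le2p\|C\|f(Z),\qquad |D^2f(Z)[CZ,CZ]|\le2p(2p-1)\|C\|^2f(Z).
\]
By It\^o's formula, $e^{-2p(\beta_0+p\beta^2)t}f(Z_t)$ is a nonnegative supermartingale starting at $\dim E$. Since $\|Z\|^{2p}\le f(Z)$, outside an event of probability $e^{-q}\dim E$ we have
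\[
 \sup_{t\le\tau}\log\|Z_t\|\le\frac q{2p}+(\beta_0+p\beta^2)\tau .
\]
For $p=\lceil\beta^{-1}\sqrt{q/\tau}\,\rceil$ the right-hand side is at most $(\beta_0+\beta^2)\tau+2\beta\sqrt{q\tau}$. By the product rule, the solution $Y$ of
\begin{equation}\label{eq:inverse}
 \rmd Y=Y\Big(-C_0+\sum_{k\ge1}C_k^2\Big)\rmd t-\sum_{k\ge1}YC_k\,\rmd W^k,\qquad Y_0=\mathrm I,
\end{equation}
is $Z^{-1}$. The first part applies to $Y^\top$ with $\beta_0+\beta^2$ in place of $\beta_0$.
\end{proof}

\subsection{Multiplicative chaining}
It is essential that the constant $\kappa$ below depends neither on $K$ nor on $c_0$.

\begin{proposition}\label{prop:chaining}
Let $a\in(0,2)$, $d>0$ and $c_0,\beta,K,L\ge1$, and put
\begin{equation}\label{eq:kappa}
 \kappa\ce2\beta\sqrt{(d+2)L}+2 .
\end{equation}
There is $n_0$, depending only on these parameters, such that the following holds for $n\ge n_0$ and $\tau\ce L/n$.

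Let $E$ be a Euclidean space with $\dim E\le e^{dn}$, and let $\cA\in\cL(E)$ be skew-symmetric. Let $(\cK,\varrho)$ be a metric space which has a $\delta$-net of at most $\exp(c_0\delta^{-a})$ points for each $\delta\in(0,1]$. Let $B_k(\xi)$, $\xi\in\cK$, be progressively measurable $\cL(E)$-valued processes with
\begin{equation}\label{eq:coeff}
 \sum_{k\ge0}\|B_k(\xi)\|^2\le\beta^2,\qquad\sum_{k\ge0}\|B_k(\xi)-B_k(\eta)\|^2\le K^2\varrho(\xi,\eta)^2 .
\end{equation}
Let $Z(\xi)$ solve $\rmd Z+\cA Z\,\rmd t=\sum_{k\ge0}B_k(\xi)Z\,\rmd W^k$ with $Z_0=\mathrm I$. Then there is a countable dense set $\cK'\subseteq\cK$ with
\[
 \PP\Big(\sup_{\xi\in\cK'}\sup_{t\le\tau}\ell(Z_t(\xi))>\kappa\Big)\le e^{-n}.
\]
\end{proposition}

\begin{proof}
Replacing $Z$ by $e^{t\cA}Z$ and $B_k$ by $e^{t\cA}B_ke^{-t\cA}$, we may assume $\cA=0$. We take $n\ge L$, so that $\tau\le1$. Define
\begin{gather*}
 q_j\ce(d+2)n+c_02^{aj}+j,\qquad b_j\ce2^{1-j}Ke^{2\kappa},\\
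 \eps_j\ce(1+\beta)b_j+2b_j^2+2b_j\big((d+2)L+c_02^{aj}+j\big)^{1/2}.
\end{gather*}
The numbers $\eps_j$ do not depend on $n$ and are summable, because $a<2$. Fix $j_0\ge1$ with $\sum_{j>j_0}\eps_j<1$. For $j\ge j_0$, let $\cK_j$ be a $2^{-j}$-net with at most $\exp(c_02^{aj})$ points, and let $\cK'\ce\bigcup_j\cK_j$.

For $\xi\in\cK_{j_0}$, Lemma~\ref{lem:log} shows that outside an event of probability $2e^{dn-q_{j_0}}$
\begin{equation}\label{eq:base}
 \sup_{t\le\tau}\ell(Z_t(\xi))\le(\beta+2\beta^2)\tau+2\beta\sqrt{q_{j_0}\tau}\le\kappa-1 .
\end{equation}
The last inequality holds for large $n$, since the middle expression tends to $\kappa-2$.

Now let $j>j_0$ and $\xi\in\cK_j$. Choose $\eta\in\cK_{j-1}$ with $\varrho(\xi,\eta)\le2^{1-j}$ and write $\Delta_k\ce B_k(\xi)-B_k(\eta)$. By \eqref{eq:inverse} and the product rule, $Y\ce Z(\eta)^{-1}Z(\xi)$ solves $\rmd Y=\sum_{k\ge0}C_kY\,\rmd W^k$ with
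\[
 C_0=Z(\eta)^{-1}\Big(\Delta_0-\sum_{k\ge1}B_k(\eta)\Delta_k\Big)Z(\eta),\qquad C_k=Z(\eta)^{-1}\Delta_kZ(\eta)\quad(k\ge1).
\]
Let $\zeta_\eta$ be the first time at which $\ell(Z(\eta))$ reaches $\kappa$. Up to this time, $\|C_0\|\le(1+\beta)b_j$ and $\sum_{k\ge1}\|C_k\|^2\le b_j^2$. We apply Lemma~\ref{lem:log} with the coefficients set to zero after $\zeta_\eta$. Outside an event of probability $2e^{dn-q_j}$ this gives
\begin{equation}\label{eq:link}
 \sup_{t\le\tau\wedge\zeta_\eta}\ell\big(Z_t(\eta)^{-1}Z_t(\xi)\big)\le\eps_j .
\end{equation}

The exceptional events have total probability at most $2e^{-2n}\sum_{j\ge1}e^{-j}\le e^{-n}$. Outside them, we claim that
\[
 \sup_{t\le\tau}\ell(Z_t(\xi))\le\kappa-1+\sum_{j_0<i\le j}\eps_i<\kappa\qquad(\xi\in\cK_j).
\]
For $j=j_0$ this is \eqref{eq:base}. If it holds for $j-1$, then $\zeta_\eta>\tau$ for all $\eta\in\cK_{j-1}$, and \eqref{eq:link} gives the claim for $j$.
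\end{proof}

\section{Setting and Assumptions}\label{sec:setting}

We study the equation
\begin{equation}\label{eq:SEE}
 \rmd U+AU\,\rmd t=\sum_{k\ge0}G_k(U)\,\rmd W^k,\qquad U_0=\xi,
\end{equation}
on a real separable Hilbert space $X$.

\begin{assumption}[Spaces and group]\label{ass:spaces}
Let $\Lambda\ge1$ be a self-adjoint operator on $X$ with compact resolvent. For $r\ge0$ let $X_r\ce\mathrm D(\Lambda^r)$ with the norm $\|u\|_r\ce\|\Lambda^ru\|_X$. Let $P_N\ce\mathbf 1_{[1,N]}(\Lambda)$ and $E_N\ce P_NX$. Suppose that
\begin{enumerate}[(a)]
\item there are $C,d>0$ with $\dim E_N\le CN^d$ for all $N\ge1$;
\item $-A$ generates a $C_0$-group $S$ of isometries on $X$ which leaves the eigenspaces of $\Lambda$ invariant.
\end{enumerate}
\end{assumption}

Thus $S$ commutes with $P_N$, and $A$ is skew-symmetric on $(E_N,\|\cdot\|_r)$ for every $r$. We frequently use
\begin{equation}\label{eq:bernstein}
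 \|P_Nu\|_r\le N^r\|u\|_0,\qquad\|u-P_Nu\|_0\le N^{-r}\|u\|_r .
\end{equation}

\begin{assumption}[Nonlinearities]\label{ass:nonlin}
The maps $G_k\colon X\to X$ are smooth, and there are maps $L_k\colon X\to\cL(X)$ with $G_k(u)=G_k(0)+L_k(u)u$. For all $R>0$, $j\ge0$ and $r\ge0$:
\begin{enumerate}[(a)]
\item \emph{(smoothness on $X$)} $\sum_{k\ge0}\sup_{\|u\|_0\le R}\|D^jG_k(u)\|^2<\infty$;
\item \emph{(linear growth on $X_r$)} $\sum_{k\ge0}\|G_k(0)\|_r^2<\infty$, the operators $L_k(u)$ are bounded on $X_r$, and
\[
 \sum_{k\ge0}\sup_{\substack{\|u\|_0,\|v\|_0\le R\\u\ne v}}\Big(\|L_k(u)\|_{\cL(X_r)}+\frac{\|L_k(u)-L_k(v)\|_{\cL(X_r)}}{\|u-v\|_0}\Big)^2<\infty .
\]
\end{enumerate}
\end{assumption}

Both assumptions are in force throughout Sections~\ref{sec:setting}--\ref{sec:flow}. Fix a smooth function $\chi\colon[0,\infty)\to[0,1]$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$.

\begin{definition}[Galerkin flows]
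For $N=2^n$, $n\in\N$, let $\Phi^N$ be the flow on $E_N$ which Theorem~\ref{thm:kunita} associates with
\[
 \rmd u+Au\,\rmd t=\sum_{k\ge0}\chi(\|u\|_0/N)\,P_NG_k(u)\,\rmd W^k .
\]
For fixed $\omega$, a \emph{trajectory of level $N$} is a path $t\mapsto\Phi^N_{s,t}(\omega)\xi$, $t\in\R$, with $s\in\R$ and $\xi\in E_N$.
\end{definition}

Levels $N,N'$ are always powers of two. The following entropy bound is the source of our regularity threshold.

\begin{lemma}\label{lem:entropy}
Let $r_0>d/2$, $a\in(d/r_0,2)$ and $R'\ge1$. There is $c_0$ such that every subset of $\{\|\xi\|_{r_0}\le R'\}$ has, for each $\delta\in(0,1]$, a $\delta$-net in the norm $\|\cdot\|_0$ with at most $\exp(c_0\delta^{-a})$ points.
\end{lemma}

\begin{proof}
Let $\nu\ce(4R'/\delta)^{1/r_0}$. By \eqref{eq:bernstein}, every point of the set is within $\delta/4$ of the ball of radius $R'$ in $(E_\nu,\|\cdot\|_0)$. That ball is covered by $(12R'/\delta)^{C\nu^d}$ balls of radius $\delta/4$. Double their radii, and pick one point of the set in each enlarged ball that meets it.
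\end{proof}

\section{Well-posedness and Stability}\label{sec:stability}

We first collect what It\^o's theory gives for one initial value.

\begin{theorem}[Well-posedness on $X$ and $X_r$]\label{thm:ito}
Let $r\ge0$ and $\xi\in X_r$. Equation \eqref{eq:SEE} has a unique maximal mild solution $U\in C([0,\zeta_\xi);X)$, which is unbounded in $X$ if $\zeta_\xi<\infty$. Almost surely, $U\in C([0,\zeta_\xi);X_r)$. Along a subsequence, $\Phi^N_{0,\cdot}P_N\xi\to U$ in $X$ almost surely, uniformly on compact subsets of $[0,\zeta_\xi)$.
\end{theorem}

\begin{proof}
The coefficients $\chi(\|u\|_0/R)G_k(u)$ are globally Lipschitz on $X$ and of linear growth on $X_r$, in the $\ell^2$-norm over $k$. Under these two conditions there is a unique global mild solution $U^R$, and it belongs to $L^2(\Omega;C([0,T];X_r))$ for all $T$ \cite[Thms.~4.3 and~4.4]{KV}. Patching the $U^R$ at their exit times from $\{\|u\|_0<R\}$ gives $U$.

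Let $U^{R,N}$ be the Galerkin approximation of $U^R$ in $E_N$. Since $P_N$ commutes with $S$, the Burkholder--Davis--Gundy inequality and Grönwall's lemma bound $U^R-U^{R,N}$ in $L^2(\Omega;C([0,T];X))$ by a constant times the norm of $U^R-P_NU^R$. The latter tends to zero. For $N\ge R$, the process $U^{R,N}$ agrees with $\Phi^N_{0,\cdot}P_N\xi$ until it leaves $\{\|u\|_0<R\}$. A diagonal argument over $R,T\in\N$ finishes the proof.
\end{proof}

We turn to estimates that hold for all initial values at once. For trajectories $u$ of level $N$ and $v$ of level $2N$, and for $r\ge0$, put
\[
 \cE_t^r(u,v)\ce\big(1+\|u_t\|_r^2+N^{2r}\|v_t-u_t\|_0^2\big)^{1/2}.
\]

\begin{lemma}[Stability on a short interval]\label{lem:short}
Let $r\ge r_0>d/2$ and $R\ge1$. There is $c>0$ such that for every $L\ge1$ there are $C$ and $n_0$ with the following property. For $n\ge n_0$, $N=2^n$ and $\tau=L/n$, there is an event of probability at least $1-Cn^{-4}$ on which
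\[
 \|u_t-\tilde u_t\|_0\le e^{c\sqrt L}\|u_s-\tilde u_s\|_0,\qquad\cE^r_t(u,v)\le e^{c\sqrt L}\,\cE^r_s(u,v)\qquad(s,t\in[0,\tau])
\]
for all trajectories $u,\tilde u$ of level $N$ and $v$ of level $2N$, each of which meets $\{\|\cdot\|_{r_0}\le R\}$ at some time in $[0,\tau]$.
\end{lemma}

\begin{proof}
\emph{Step 1: three linear systems.} For $u,v\in X$ and $(w,\lambda)\in X\oplus\R$ define
\[
 M_k(u,v)\ce\int_0^1DG_k(u+\vartheta(v-u))\,\rmd\vartheta,\qquad\Gamma_k(u)(w,\lambda)\ce L_k(u)w+\lambda G_k(0).
\]
Then $G_k(v)-G_k(u)=M_k(u,v)(v-u)$ and $G_k(u)=\Gamma_k(u)(u,1)$. Let $N\ge R+2$ and $N'\in\{N,2N\}$. Consider Galerkin solutions with deterministic initial values, as long as they stay in $\{\|\cdot\|_0\le R+2\}$. There the cut-off $\chi$ equals one. Each of the following processes $z$ then solves a linear equation $\rmd z+\cA z\,\rmd t=\sum_{k\ge0}B_kz\,\rmd W^k$, where $\cA$ acts as $A$ on the Galerkin spaces and as zero on $\R$.
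\begin{enumerate}[(i)]
\item For $u,\tilde u$ of level $N'$, take $z=\tilde u-u$ in $(E_{N'},\|\cdot\|_0)$ and $B_k=P_{N'}M_k(u,\tilde u)$.
\item For $u$ of level $N'$, take $z=(u,1)$ in $(E_{N'},\|\cdot\|_{r_0})\oplus\R$ and $B_k=(P_{N'}\Gamma_k(u),0)$.
\item For $u$ of level $N$ and $v$ of level $2N$, take $z=(N^r(v-u),u,1)$ in the space $(E_{2N},\|\cdot\|_0)\oplus(E_N,\|\cdot\|_r)\oplus\R$ and
\[
 B_k(e,w,\lambda)=\Big(P_{2N}M_k(u,v)e+N^r(P_{2N}-P_N)\Gamma_k(u)(w,\lambda),\;P_N\Gamma_k(u)(w,\lambda),\;0\Big).
\]
\end{enumerate}
In each case $\cA$ is skew-symmetric, and the dimension is at most $e^{dn}$ for large $n$. By \eqref{eq:bernstein}, $N^r(P_{2N}-P_N)$ is a contraction from $X_r$ to $X$. Hence Assumption~\ref{ass:nonlin} yields $\beta\ge1$, depending only on $R,r_0,r$, with two properties. We have $\sum_k\|B_k\|^2\le\beta^2$. Also, $(B_k)_k$ is $\beta$-Lipschitz, in the $\ell^2$-sum of operator norms, as a function of the one or two states on which it depends. Here pairs of states carry the maximum of the two $X$-distances.

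\emph{Step 2: stopping the flow.} Define $\kappa$ by \eqref{eq:kappa}, let $R'\ce e^\kappa(R+2)$, and put
\[
 \cK_{N'}\ce\{\xi\in E_{N'}:\|\xi\|_0\le R+1,\ \|\xi\|_{r_0}\le R'\}.
\]
This set is compact and convex and has nonempty interior. Let $\zeta$ be the first time at which, for some $N'\in\{N,2N\}$ and some $\xi\in\cK_{N'}$,
\begin{equation}\label{eq:stop}
 \|D\Phi^{N'}_{0,t}(\xi)\|\ge2e^\kappa\qquad\text{or}\qquad\|\Phi^{N'}_{0,t}\xi-S(t)\xi\|_0\ge\tfrac12 .
\end{equation}
The operator norm is taken with respect to $\|\cdot\|_0$. The suprema of these quantities over $\cK_{N'}$ are continuous adapted processes, so $\zeta$ is a stopping time. Up to time $\zeta$, the map $\Phi^{N'}_{0,t}$ is $2e^\kappa$-Lipschitz on $\cK_{N'}$ and takes values in $\{\|\cdot\|_0\le R+2\}$.

Index the systems of Step 1 by their one or two initial values in the sets $\cK_{N'}$, and set $B_k=0$ after $\zeta$. Then \eqref{eq:coeff} holds with $K=2\beta e^\kappa$. Lemma~\ref{lem:entropy} gives the entropy bound, with $a$ and $c_0$ independent of $N$. We apply Proposition~\ref{prop:chaining} to the five systems. Up to time $\zeta$ we have $z_t=Z_tz_0$. So, for large $n$ and outside an event of probability $5e^{-n}$,
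\begin{equation}\label{eq:twosided}
 e^{-\kappa}|z_0|\le|z_t|\le e^\kappa|z_0|\qquad(t\le\tau\wedge\zeta)
\end{equation}
for a dense set of initial values. By continuity of the Galerkin flows, \eqref{eq:twosided} holds for all initial values in the sets $\cK_{N'}$.

\emph{Step 3: the flow is not stopped.} By \eqref{eq:twosided} for system (i), $\Phi^{N'}_{0,t}$ is $e^\kappa$-Lipschitz on $\cK_{N'}$ for $t\le\tau\wedge\zeta$. Thus $\|D\Phi^{N'}_{0,t}\|\le e^\kappa$ on $\cK_{N'}$.

Next, take a net of $\cK_{N'}$ of mesh $1/(8e^\kappa+8)$, with cardinality bounded independently of $N$. For a point $\xi$ of this net and $t\le\zeta$,
\[
 \|\Phi^{N'}_{0,t}\xi-S(t)\xi\|_0=\Big\|\sum_{k\ge0}\int_0^tS(-s)P_{N'}G_k(\Phi^{N'}_{0,s}\xi)\,\rmd W^k_s\Big\|_0 .
\]
The integrands are bounded in $\ell^2(X)$, uniformly in $N$. By the Burkholder--Davis--Gundy inequality with exponent eight, this expression is at most $1/4$ on $[0,\tau\wedge\zeta]$ for all points of the net, outside an event of probability $C\tau^4$. The Lipschitz bound then gives the bound $3/8$ on all of $\cK_{N'}$.

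Therefore neither inequality in \eqref{eq:stop} holds at time $\tau\wedge\zeta$. We conclude that $\zeta>\tau$ and that \eqref{eq:twosided} holds on $[0,\tau]$, with probability at least $1-Cn^{-4}$. We work on this event.

\emph{Step 4: arbitrary starting times.} Let $u$ be a trajectory of level $N'$ with $\|u_s\|_{r_0}\le R$ for some $s\in[0,\tau]$. We claim that $u_0\in\cK_{N'}$.

Let $\xi$ be a boundary point of $\cK_{N'}$ and $t\in[0,\tau]$. If $\|\xi\|_0=R+1$, then $\|\Phi^{N'}_{0,t}\xi\|_0>R$ because $\zeta>\tau$. If $\|\xi\|_{r_0}=R'$, then \eqref{eq:twosided} for system (ii) gives $1+\|\Phi^{N'}_{0,t}\xi\|_{r_0}\ge R+2$. In both cases $\Phi^{N'}_{0,t}\xi\ne u_s$. So the continuous curve $t\mapsto\Phi^{N'}_{t,0}u_s$ does not meet the boundary of $\cK_{N'}$ for $t\in[0,\tau]$. It starts at $u_s\in\cK_{N'}$, and at $t=s$ it equals $u_0$. This proves the claim.

Hence \eqref{eq:twosided} applies to the trajectories in the statement and yields $|z_t|\le e^{2\kappa}|z_s|$ for $s,t\in[0,\tau]$. Systems (i) and (iii) give the two asserted estimates, since $2\kappa\le c\sqrt L$ with $c$ depending only on $\beta$ and $d$.
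\end{proof}

\begin{proposition}[Pathwise stability and consistency]\label{prop:stability}
There is a shift-invariant event $\Omega^*$ of probability one with the following property. Let $\omega\in\Omega^*$, let $r\ge r_0>d/2$ be rational, and let $R,T,\eps>0$. Then there is $N_0$ such that, for $N\ge N_0$,
\begin{align}
 \|u_t-\tilde u_t\|_0&\le N^\eps\|u_s-\tilde u_s\|_0,\label{eq:stab}\\
 \|v_t-u_t\|_0&\le N^\eps\big(\|v_s-u_s\|_0+N^{-r}(1+\|u_s\|_r)\big)\label{eq:cons}
\end{align}
whenever $s,t\in[-T,T]$, and $u,\tilde u$ and $v$ are trajectories of levels $N,N$ and $2N$ whose $X_{r_0}$-norms are less than $R$ at all times between $s$ and $t$.
\end{proposition}

\begin{proof}
Let $\Omega^*$ be the set of all $\omega$ with the stated property. It suffices to consider $R,T,1/\eps\in\N$. The hypothesis on the trajectories is an open condition on the times and initial values, and the conclusion is a closed one. So countably many of them suffice, and $\Omega^*$ is measurable. It is shift-invariant, since the trajectories for $\theta_h\omega$ are time translates of those for $\omega$ and $T$ is arbitrary.

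Fix the parameters, take $c$ from Lemma~\ref{lem:short}, and choose $L$ with $2cT/\sqrt L<\eps\log2$. Cover $[-T,T]$ by at most $2Tn/L+2$ consecutive intervals of length $L/n$. The shifts preserve $\PP$ and $\sum_nn\cdot n^{-4}<\infty$. By the Borel--Cantelli lemma, almost surely the conclusion of Lemma~\ref{lem:short} holds on all these intervals for all large $n$. Multiplying the estimates gives the factor
\[
 \exp\big(c\sqrt L\,(2Tn/L+2)\big),
\]
which is at most $2^{\eps n}=N^\eps$ for large $n$. This proves \eqref{eq:stab} and $\cE_t^r(u,v)\le N^\eps\cE_s^r(u,v)$. The latter implies \eqref{eq:cons}.
\end{proof}

\section{Existence of the Flow}\label{sec:flow}

Apart from the identification with the It\^o solution, this section is deterministic. We fix $\omega\in\Omega^*$ and write $[s,t]$ for the closed interval between $s$ and $t$, in either order. The first lemma shows that a bound on one sufficiently fine Galerkin approximation controls all finer ones.

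\begin{lemma}\label{lem:onelevel}
Let $d/2<r_0<\rho<r$ with $r_0,r$ rational, and let $R,T\ge1$. There is a level $N_1$ with the following property. Let $s,t\in[-T,T]$, $\|\xi\|_r\le R$, and $u^N\ce\Phi^N_{s,\cdot}P_N\xi$. If $\sup_{[s,t]}\|u^{N_1}\|_{r_0}\le R$, then for all $N\ge N_1$
\begin{equation}\label{eq:cauchy}
 \sup_{[s,t]}\|u^N\|_{r_0}\le R+1,\qquad\sup_{[s,t]}\|u^{2N}-u^N\|_0\le N^{-\rho}.
\end{equation}
\end{lemma}

\begin{proof}
Apply Proposition~\ref{prop:stability} with radius $R+2$ and $\eps=(r-\rho)/2$. Choose $N_1\ge N_0$ so large that $2R+1\le N_1^\eps$ and $\sum_{N\ge N_1}(2N)^{r_0}N^{-\rho}\le1$, where the sum is over levels.

We prove the second estimate by induction. Suppose that it holds for the levels $N'$ with $N_1\le N'<N$. By \eqref{eq:bernstein},
\[
 \sup_{[s,t]}\|u^N\|_{r_0}\le R+\sum_{N_1\le N'<N}(2N')^{r_0}N'^{-\rho}\le R+1 .
\]
At time $s$ we have $\|u^{2N}_s\|_{r_0}\le R$ and $\|u^{2N}_s-u^N_s\|_0\le RN^{-r}$. Let $t'\in[s,t]$ be such that $\|u^{2N}\|_{r_0}<R+2$ on $[s,t']$. On this interval \eqref{eq:cons} gives
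\[
 \|u^{2N}-u^N\|_0\le(2R+1)N^{\eps-r}\le N^{-\rho},
\]
and hence $\|u^{2N}\|_{r_0}\le R+1$. By continuity we can take $t'=t$.
\end{proof}

\begin{definition}\label{def:flow}
Let $s\in\R$ and $\xi\in X_r$ for some $r>d/2$, and choose a rational $r_0\in(d/2,r)$. Put
\[
 I(s,\xi)\ce\Big\{t\in\R:\sup_N\sup_{[s,t]}\|\Phi^N_{s,\cdot}P_N\xi\|_{r_0}<\infty\Big\},\qquad\varphi_{s,t}\xi\ce\lim_{N\to\infty}\Phi^N_{s,t}P_N\xi\quad(t\in I(s,\xi)).
\]
\end{definition}

If $t\in I(s,\xi)$, then Lemma~\ref{lem:onelevel} applies with a sufficiently large $R$ and with exponents arbitrarily close to $r$. By \eqref{eq:cauchy} and \eqref{eq:bernstein}, the Galerkin approximations converge in $C([s,t];X_\rho)$ for every $\rho<r$. So the limit exists, and the interval $I(s,\xi)$ does not depend on $r_0$. Moreover,
\begin{equation}\label{eq:rate}
 \|\Phi^N_{s,t}P_N\xi-\varphi_{s,t}\xi\|_0=O(N^{-\rho})\qquad\text{for every }\rho<r .
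\end{equation}

\begin{theorem}\label{thm:main}
Let Assumptions~\ref{ass:spaces} and~\ref{ass:nonlin} hold and let $r>d/2$. For every $\omega\in\Omega^*$:
\begin{enumerate}[(i)]
\item The set $\{(s,t,\xi)\in\R^2\times X_r:t\in I(s,\xi)\}$ is open and contains all points $(s,s,\xi)$. For each $\rho<r$, the maps $\Phi^N_{s,t}P_N\xi$ converge in $X_\rho$ locally uniformly on this set, and $\varphi$ is continuous from it into $X_\rho$.
\item If $t\in I(s,\xi)$ and $\eta=\varphi_{s,t}\xi$, then $I(t,\eta)=I(s,\xi)$, and $\varphi_{t,t'}\eta=\varphi_{s,t'}\xi$ for all $t'$ in this interval.
\item If $t^*$ is a finite endpoint of $I(s,\xi)$, then $\|\varphi_{s,t}\xi\|_\rho\to\infty$ as $t\to t^*$, for every $\rho\in(d/2,r)$.
\end{enumerate}
Furthermore, for each $\xi\in X_r$, almost surely $\sup I(0,\xi)=\zeta_\xi$ and $\varphi_{0,t}\xi=U_t$ for $0\le t<\zeta_\xi$.

In particular, \eqref{eq:SEE} generates a local flow on $X_{r-}\ce\bigcap_{\rho<r}X_\rho$ for every $r\in(d/2,\infty]$.
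\end{theorem}

\begin{proof}
Decreasing $r$ slightly, we may assume in (i)--(iii) that it is rational. Fix a rational $r_0\in(d/2,r)$.

(i) Clearly $s\in I(s,\xi)$. Let $t\in I(s,\xi)$. Choose $T>\max\{|s|,|t|,1\}$ and $R\ge1$ strictly larger than $\|\xi\|_r$ and than the supremum in Definition~\ref{def:flow}. Apply Lemma~\ref{lem:onelevel} with an exponent in $(\max\{r_0,\rho\},r)$. Since $\Phi^{N_1}$ is continuous, the hypothesis of that lemma holds on a neighbourhood of $(s,t,\xi)$ in $\R^2\times X_r$. By \eqref{eq:cauchy}, this neighbourhood belongs to the domain of $\varphi$, and the Galerkin flows converge uniformly on it in $X_\rho$.

We also record a uniform existence time. Apply Lemma~\ref{lem:onelevel} with $R+1$ and $T+1$, and use the uniform continuity of $\Phi^{N_1}$ on compact sets. This gives $\delta>0$ such that
\begin{equation}\label{eq:uniformtime}
 [s-\delta,s+\delta]\subseteq I(s,\xi)\qquad\text{whenever }|s|\le T\text{ and }\|\xi\|_r\le R .
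\end{equation}

(ii) Let $u^N\ce\Phi^N_{s,\cdot}P_N\xi$ and $\tilde u^N\ce\Phi^N_{t,\cdot}P_N\eta$. Choose $\rho\in(r_0,r)$ and $\eps\in(0,\rho-r_0)$. By \eqref{eq:rate},
\[
 \|u^N_t-\tilde u^N_t\|_0=\|P_N(u^N_t-\eta)\|_0=O(N^{-\rho}).
\]
Suppose that one of the two sequences is bounded by $R$ in $X_{r_0}$ on an interval $[t,t']$. For large $N$, the other has norm at most $R+1$ at time $t$. As long as its norm is less than $R+2$, estimates \eqref{eq:stab} and \eqref{eq:bernstein} give
\[
 \|u^N-\tilde u^N\|_{r_0}=O(N^{r_0+\eps-\rho})=o(1).
\]
By continuity, this holds on all of $[t,t']$ for large $N$. So both sequences are bounded on $[t,t']$ and have the same limit. Since $(u^N)$ is bounded on $[s,t]$, assertion (ii) follows.

(iii) Otherwise there are $t_j\to t^*$ for which $\varphi_{s,t_j}\xi$ is bounded in $X_{r'}$, for a rational $r'\in(d/2,\rho]$. By (ii) and \eqref{eq:uniformtime} with $r'$ in place of $r$, the interval $I(s,\xi)$ contains $[t_j-\delta,t_j+\delta]$ for all $j$. This is a contradiction.

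Now fix $\xi\in X_r$ and put $t^+\ce\sup I(0,\xi)$. By Theorem~\ref{thm:ito}, almost surely $\varphi_{0,t}\xi=U_t$ for $0\le t<t^+\wedge\zeta_\xi$. If $t^+<\zeta_\xi$, then $U$ is bounded in $X_r$ on $[0,t^+]$, contrary to (iii). If $\zeta_\xi<t^+$, then $U$ is bounded in $X$ on $[0,\zeta_\xi)$ by (i), contrary to Theorem~\ref{thm:ito}. Thus $t^+=\zeta_\xi$.

Finally, set $I(\omega,\xi)\ce I(0,\xi)$ and $\varphi(t,\omega,\xi)\ce\varphi_{0,t}\xi$. These objects are measurable, being defined by countable suprema and limits. Applying (i) with all exponents in $(d/2,r)$ gives (F1) on $X_{r-}$. The identity $\Phi^N_{0,t}(\theta_s\omega)=\Phi^N_{s,s+t}(\omega)$ passes to the limit, and so (ii) gives (F2).
\end{proof}

\begin{corollary}\label{cor:generic}
Let $r\in(d/2,\infty]$ and suppose that $\zeta_\xi=\infty$ almost surely for each $\xi\in X_{r-}$. Then, almost surely, $\{\xi:[0,\infty)\subseteq I(\omega,\xi)\}$ is a dense $G_\delta$-subset of $X_{r-}$.
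\end{corollary}

\begin{proof}
The set is the intersection of the open sets $\{\xi:T\in I(\omega,\xi)\}$ over $T\in\N$. Almost surely it contains a given countable dense set.
\end{proof}

\section{Applications to Hyperbolic Equations}\label{sec:applications}

\subsection{Nemytskii operators}
Let $\sigma>d/2$, $X\ce H^\sigma$ and $\Lambda\ce(1-\Delta)^{1/2}$, so that $X_r=H^{\sigma+r}$. Under the hypotheses of Theorem~\ref{thm:intro}, Assumption~\ref{ass:spaces} follows from Weyl's law. The next lemma is Meyer's linearisation \cite{Meyer}, with attention to the dependence on $u$.

\begin{lemma}\label{lem:meyer}
The coefficients of Theorem~\ref{thm:intro} satisfy Assumption~\ref{ass:nonlin}.
\end{lemma}

\begin{proof}
Let $g=g_k$, and first let $\cM=\T^d$. Let $Q_j$, $j\ge0$, be smooth Littlewood--Paley projections to frequencies $\lesssim2^j$. Put $Q_{-1}\ce0$ and $\Delta_j\ce Q_j-Q_{j-1}$. Telescoping gives $g(\cdot,u)-g(\cdot,0)=L(u)u$, where
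\[
 L(u)w\ce\sum_{j\ge0}m_j(u)\Delta_jw,\qquad m_j(u)\ce\int_0^1\partial_zg(\cdot,Q_{j-1}u+\vartheta\Delta_ju)\,\rmd\vartheta .
\]
Let $\|u\|_{L^\infty},\|v\|_{L^\infty}\le R$ and $l\in\N$. By the chain rule and Bernstein's inequality, for $|\alpha|\le l$,
\[
 \|\partial^\alpha m_j(u)\|_{L^\infty}\le C_g2^{j|\alpha|},\qquad\|\partial^\alpha(m_j(u)-m_j(v))\|_{L^\infty}\le C_g2^{j|\alpha|}\|u-v\|_{L^\infty}.
\]
Here $C_g$ is $C(l,R)$ times the $C^{l+2}$-norm of $g$ on a compact set that depends only on $R$.

If functions $m_j$ satisfy $\|\partial^\alpha m_j\|_{L^\infty}\le\mu2^{j|\alpha|}$ for $|\alpha|\le l$, then
\[
 \|\Delta_i(m_j\Delta_jw)\|_{L^2}\lesssim\mu\min\{1,2^{(j-i)l}\}\|\Delta_jw\|_{L^2}.
\]
For $0<\rho<l$, Young's inequality for sequences therefore gives $\|\sum_jm_j\Delta_jw\|_{H^\rho}\lesssim\mu\|w\|_{H^\rho}$. We apply this to $m_j(u)$ and to $m_j(u)-m_j(v)$ with $\rho=\sigma+r$. Since $H^\sigma\hookrightarrow L^\infty$ and $\sum_kC_{g_k}^2<\infty$, part (b) follows.

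For general $\cM$, choose a finite partition of unity $(\psi_i)$ and cut-offs $\tilde\psi_i$ equal to one on $\operatorname{supp}\psi_i$, all supported in coordinate patches. Then $g(\cdot,u)=\sum_i(\psi_ig)(\cdot,\tilde\psi_iu)$. Identify each patch with an open subset of $\T^d$ and apply the above to each summand.

The same estimate with $r=0$ bounds $\partial_z^jg(\cdot,u)$ in $H^\sigma$ for all $j$, uniformly for $u$ in bounded sets. Since $H^\sigma$ is an algebra, Taylor's formula shows that $G_k$ is smooth and that $D^jG_k(u)$ is multiplication by $\partial_z^jg_k(\cdot,u)$. This gives part (a).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:intro}]
Since $\gamma>d$, we can choose $\sigma>d/2$ with $r\ce\gamma-\sigma>d/2$. Theorem~\ref{thm:main} gives a local flow on $X_{r-}=H^{\gamma-}$. By (F1) and (F2), $\varphi(t,\omega,\cdot)$ is a homeomorphism between open sets, with inverse $\varphi(-t,\theta_t\omega,\cdot)$. It remains to prove smoothness.

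The tangent equation, with operator $A\oplus A$ and coefficients $(u,h)\mapsto(G_k(u),DG_k(u)h)$, satisfies the hypotheses of Theorem~\ref{thm:intro} with $2m$ components. Denote its flow by $\hat\varphi$ and its intervals of existence by $\hat I$. In the open ball of radius $N$, its Galerkin flow solves the same SDE as
\[
 \Psi^N_{s,t}(\xi,h)\ce\big(\Phi^N_{s,t}\xi,\,D\Phi^N_{s,t}(\xi)h\big).
\]
By pathwise uniqueness for a countable dense set of starting points, and by continuity, the two flows almost surely have the same trajectory segments in this ball. This property is shift-invariant, and we add it to the definition of $\Omega^*$. Hence $\hat I$ and $\hat\varphi$ are given by Definition~\ref{def:flow} with $\Psi^N$ in place of the Galerkin flow.

In particular, $\hat I(s,(\xi,0))=I(s,\xi)$. If $t$ belongs to this interval, then $t\in\hat I(s,(\xi,h))$ for small $h$ by Theorem~\ref{thm:main}(i). Since $\Psi^N$ is linear in $h$, the same holds for all $h$. Thus both $\Phi^N_{s,t}P_N\xi$ and its directional derivative $D\Phi^N_{s,t}(P_N\xi)P_Nh$ converge locally uniformly, in each $X_\rho$ with $\rho<r$. It follows that $\varphi_{s,t}$ has a directional derivative, which is the second component of $\hat\varphi_{s,t}$ and is therefore continuous. Applying the same argument to $\hat\varphi$ and iterating, we obtain smoothness on a countable intersection of shift-invariant events of full measure.
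\end{proof}

\subsection{Schrödinger, Dirac and Maxwell's equations}
Identifying $\mathbb C$ with $\R^2$, Theorem~\ref{thm:intro} applies to
\begin{equation}\label{eq:NLS}
 \rmd U=\big(\iu\Delta U+\phi(U)\big)\,\rmd t+\sum_{k\ge1}q_k\,\psi(U)\,\rmd W^k
\end{equation}
on any closed manifold. Here $\phi,\psi\colon\mathbb C\to\mathbb C$ are smooth in the real sense, and $\sum_k\|q_k\|_{C^j}^2<\infty$ for all $j$. Stratonovich noise is covered as well, since the correction term is again a smooth Nemytskii operator.

On the circle we obtain a local flow on $H^{\gamma-}$ for every $\gamma>1$. Suppose in addition that $\phi$ and $\psi$ have bounded first derivatives. Then the coefficients have linear growth on $H^1$. If we choose $\sigma<1$, the truncated solutions $U^R$ in the proof of Theorem~\ref{thm:ito} are bounded in $L^2(\Omega;C([0,T];H^1))$ uniformly in $R$. So all It\^o solutions are global, and Corollary~\ref{cor:generic} applies to \eqref{eq:NLS}.

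On $\T^d$, we may take for $A$ any real Fourier multiplier with a skew-Hermitian matrix symbol. This includes the Airy operator and every symmetric hyperbolic system $A=\sum_jA_j\partial_j$ with constant coefficients. In particular, the Dirac equation and Maxwell's equations on $\T^3$, with arbitrary smooth nonlinear sources and noise coefficients as in Theorem~\ref{thm:intro}, generate local flows on $H^{\gamma-}$ for $\gamma>3$.

\subsection{Necessity of the loss of derivatives}

\begin{proof}[Proof of Theorem~\ref{thm:negative}]
The equation is linear and globally well-posed in each $H^\gamma$. Let $U^{(k)}$ be the solution with initial value $e_k(x)=e^{\iu kx}$, $k\ge0$. The closed span of $\{e_j:j\ge k\}$ is invariant, and the Fourier coefficients satisfy
\[
 \rmd\hat U_j=-\iu j^2\hat U_j\,\rmd t+\hat U_{j-2}\,\rmd W^1 .
\]
Hence $\hat U^{(k)}_k(t)=e^{-\iu k^2t}$ and
\[
 \hat U^{(k)}_{k+2}(t)=e^{-\iu(k+2)^2t}\int_0^te^{4\iu(k+1)s}\,\rmd W^1_s .
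\]
Take $t=\pi/2$. The real parts of these integrals are $\int_0^{\pi/2}\cos(4(k+1)s)\,\rmd W^1_s$. They are independent centred Gaussian variables of variance $\pi/4$, and so they are almost surely unbounded. Consequently,
\begin{equation}\label{eq:unbounded}
 \sup_{k\ge0}\frac{\|U^{(k)}_{\pi/2}\|_{H^\gamma}}{\|e_k\|_{H^\gamma}}=\infty\qquad\text{almost surely.}
\end{equation}
Suppose that the equation generates a local flow $\varphi$ on $H^\gamma$. Almost surely, $\varphi(\pi/2,\omega,\lambda e_k)=\lambda U^{(k)}_{\pi/2}$ for all $k\ge0$ and all rational $\lambda$. By (F1), $\varphi(\pi/2,\omega,\cdot)$ is bounded on a neighbourhood of zero. This contradicts \eqref{eq:unbounded}.
\end{proof}

\end{document}
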